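# Branching of solitons in the nonlinear Schrödinger equation driven by jump processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the long-time behaviour of the focusing cubic Schrödinger equation on the line under a translation invariant multiplicative Lévy noise with rare jumps. Let $\eta$ be a Poisson random measure, possibly of infinite activity, on a space $Z$ of compactly supported complex functions. The equation is
$$du=\frac i\varepsilon\,(u_{xx}+2|u|^2u)\,dt+b\,u\,dt+\int_Z z\,u(t-)\,\eta(dz,dt).$$
The jumps need not be small, and a single jump can destroy a soliton or split it into several. For generic data of any size, we prove that the Zakharov–Shabat eigenvalues of $u$ converge as $\varepsilon\to0$ to a branching Markov process. At most times, $u$ is uniformly close to the sum of the corresponding solitons. We first prove a time-averaged soliton resolution for the unperturbed flow. From it we deduce that the radiation, although it has mass of order one and is itself hit by the noise, never condenses into new solitons.

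## 1. Introduction

This paper concerns the fate of solitons for the equation
$$du=\frac i\varepsilon\,(u_{xx}+2|u|^2u)\,dt+b\,u\,dt+\int_Z z\,u(t-)\,\eta(dz,dt),\qquad u(0)=u_0,\quad x\in\mathbb R.\tag{1.1}$$
Here $b\in\mathbb R$ is a linear gain or loss, and the intensity of the Poisson random measure $\eta$ is invariant under translations in $x$. An atom $(z,t)$ of $\eta$, called a *kick*, multiplies the solution by $1+z(x)$. In the variable $t/\varepsilon$, (1.1) is the cubic equation with kicks of order one arriving at a rate of order $\varepsilon$ per unit length. We ask what becomes of the solitons after they have been hit many times.

Such equations model optical fibres with randomly placed amplifiers or impurities. Villarroel and Montero [24] considered isolated jumps and sought the laws of physical observables. De Bouard and Hausenblas [5] allowed function-valued jumps of infinite activity and constructed martingale solutions in the defocusing case. Uniqueness and well-posedness followed in [6, 7]. The energy-critical case, with scattering when the noise fades in time, is treated in [21]. These works do not follow the solitons.

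In physics the standard tool is the adiabatic approximation [16, 13, 14]. One computes the effect of the perturbation on an isolated soliton, discards the radiation, and iterates. On the time scale of (1.1), however, the discarded radiation has mass of order one. It keeps receiving kicks and the equation is focusing, so it could form new solitons.

The closest rigorous results concern one soliton and a small Gaussian noise. For KdV, de Bouard and Debussche [4] and Westdorp and Hupkes [25] reach times that are small compared with the inverse variance of the noise. Holmer and Zhang [15] derive a closed equation for the speed and position, using Itô calculus for the Lax eigenvalue. For the Schrödinger equation, large deviations of the arrival time are obtained in [9]. Averaging of spectral quantities for a damped equation on the circle goes back to Kuksin and Piatnitski [19]. Without noise, soliton resolution is known in weighted spaces [3], but those estimates are not uniform over the states met here, which spread over distances of order $1/\varepsilon$.

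We justify the adiabatic approximation for jumps of order one, any finite number of solitons, and arbitrary bounded intervals of the slow time $t$. The limit is a particle system in which solitons evolve independently, die and reproduce. Two ingredients are needed.

* A virial identity, combined with the trace formulas, shows that if the remaining spectrum is controlled at distance $h$ from the real axis, then the radiation has size $O(h)$ at most times. The use of an interaction virial for a focusing equation follows [10], and the use of stationary measures is in the spirit of [8].
* The noise increases such a height $h$ at a rate at most $Ch\log(1/h)$. As in Osgood's uniqueness criterion, a height that starts at zero stays there.

**Notation.** We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R)$ and $\zeta=\xi+i\kappa$ for points of the upper half-plane $\mathbb C_+$. The flow of $iu_t+u_{xx}+2|u|^2u=0$ is $S_t$. It conserves
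$$M=\|u\|_2^2,\qquad P=\int\operatorname{Im}(\bar uu_x),\qquad E=\|u_x\|_2^2-\|u\|_4^4 .$$
Put $Q_\zeta(x)=2\kappa e^{-2i\xi x}\operatorname{sech}(2\kappa x)$, so that $\|Q_\zeta\|_1=\pi$ and $M(Q_\zeta)=4\kappa$. A *soliton* with eigenvalue $\zeta$ and centre $x_0$ is a function $e^{i\vartheta}Q_\zeta(\cdot-x_0)$. Finally, $B_{\zeta_0}(\zeta)=(\zeta-\zeta_0)/(\zeta-\bar\zeta_0)$.

## 2. Preliminaries and main result

Let $Z_0$ be the space of $C^2$ functions $\mathbb R\to\mathbb C$ that vanish outside $[-1,1]$, and let $\nu_0\ne0$ be a measure on $Z_0\setminus\{0\}$. Put $Z=Z_0\times\mathbb R$ and $\nu=\nu_0\otimes dy$, and identify $(z_0,y)$ with the function $z=z_0(\cdot-y)$. Let $\eta$ be a Poisson random measure with compensator $\nu(dz)\,dt$, and $\tilde\eta$ the compensated measure.

**Hypothesis 1.** The measure $\nu_0$ has bounded support, and $\int\|z\|_{C^2}\,\nu_0(dz)<\infty$.

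The total mass of $\nu_0$ may be infinite. The number $c_\nu=\int_Zz(x)\,\nu(dz)$ does not depend on $x$. The integral in (1.1) means $\int_Z zu\,\tilde\eta(dz,dt)+c_\nu u\,dt$.

**Lemma 2.1.** *For $u_0\in H^2$, equation (1.1) has a unique global mild solution $u^\varepsilon$, càdlàg in $H^2$. For each $T$, the variables $\sup_{t\le T}\|u^\varepsilon(t)\|_{H^1}$ are bounded in probability, uniformly in $\varepsilon$.*

*Proof.* For $k\le2$ we have $\int\|zu\|_{H^k}^2\,\nu(dz)\le C\|u\|_{H^k}^2$. The cubic term is locally Lipschitz on $H^2$, with norm at most $C\|u\|_{H^1}^2\|u\|_{H^2}$. The usual contraction argument [22] therefore gives a solution that continues as long as its $H^1$ norm is bounded.

Since $\|u\|_4^4\le\frac12\|u_x\|_2^2+\frac12M^3$, the conserved functional $\mathcal H=1+M+E+M^3$ controls $\|u\|_{H^1}^2$ and $\|u\|_4^4$. Hypothesis 1 gives $\int|\mathcal H((1+z)u)-\mathcal H(u)|\,\nu(dz)\le C\mathcal H(u)$. Hence $e^{-Ct}\mathcal H(u^\varepsilon(t))$ is a positive local supermartingale, with $C$ independent of $\varepsilon$. ∎

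For $u\in L^2$ and $\zeta\in\mathbb C_+$, consider the Zakharov–Shabat system
$$\psi'=\begin{pmatrix}0&u\\-\bar u&2i\zeta\end{pmatrix}\psi .\tag{2.1}$$
Since $(|\psi|^2)'=-4\kappa|\psi_2|^2$, its transfer matrices $T(x,y)$, $y\le x$, are contractions. Define the column $p$, the row $q$ and the functions $a$, $n$ by
$$p(x)=T(x,-\infty)e_1,\quad q(x)=e_1^{\top}T(\infty,x),\quad a(\zeta;u)=q(x)p(x),\quad n(\zeta;u)=-\log|a(\zeta;u)|\ge0 .$$
The zeros of $a$ in $\mathbb C_+$ are the *eigenvalues* of $u$. We write $\Sigma(u)$ for their multiset, and $\Sigma_h(u)$ for those with $\kappa\ge h$. If $u\in L^1$, then $a$ extends continuously to the real axis.

The next hypothesis says that the kicks are generic.

**Hypothesis 2.** For every soliton $Q$:

(i) for $\nu$-almost every $z$, the function $a(\cdot;(1+z)Q)$ has no real zero;

(ii) for every $k\ge1$, on the set where $\Sigma((1+z)Q)$ has $k$ points, the image of $\nu$ under $z\mapsto\Sigma((1+z)Q)$ is absolutely continuous with respect to Lebesgue measure on $\mathbb C_+^k$.

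Let $\mathcal O$ be the space of finite subsets of $\mathbb C_+$ whose points have distinct real parts. It is the disjoint union over $k\ge0$ of the open sets $\{\xi_1<\dots<\xi_k\}\subset\mathbb C_+^k$. Let $\mathcal O\cup\{\partial\}$ be its one-point compactification. Functions $F\in C^1_c(\mathcal O)$ are extended by zero to all multisets.

**Definition 2.2.** The *soliton branching process* is the Markov process $\boldsymbol\zeta_t$ with generator
$$\mathcal AF(\boldsymbol\zeta)=\sum_{\zeta\in\boldsymbol\zeta}\Big\{2b\,\kappa\,\partial_\kappa F(\boldsymbol\zeta)+\int_Z\Big[F\big((\boldsymbol\zeta\setminus\{\zeta\})\cup\Sigma((1+z)Q_\zeta)\big)-F(\boldsymbol\zeta)\Big]\nu(dz)\Big\}.$$

Thus the particles are independent, each follows $\dot\kappa=2b\kappa$, and a kick replaces a particle by the eigenvalues of the kicked soliton. Section 5 shows that this process is well defined for all times.

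**Theorem 2.3.** *Assume Hypotheses 1 and 2. Let $u_0\in H^2\cap L^1$ be such that $a(\cdot;u_0)$ has no real zero and $\Sigma(u_0)\in\mathcal O$. Let $T>0$. Then there are numbers $h_\varepsilon\to0$, $L_\varepsilon\to\infty$ and càdlàg processes $\boldsymbol\zeta^\varepsilon$ such that, as $\varepsilon\to0$:*

1. *with probability tending to one, $\Sigma_{h_\varepsilon}(u^\varepsilon(t))=\boldsymbol\zeta^\varepsilon_t$ for all $t\le T$;*
2. *$\boldsymbol\zeta^\varepsilon$ converges in law, in the Skorokhod space $\mathbb D([0,T];\mathcal O\cup\{\partial\})$, to the soliton branching process started at $\Sigma(u_0)$;*
3. *in measure on $[0,T]\times\Omega$,*
$$\inf\Big\|u^\varepsilon(t)-\sum_{\zeta_j\in\boldsymbol\zeta^\varepsilon_t}e^{i\vartheta_j}Q_{\zeta_j}(\cdot-x_j)\Big\|_\infty\longrightarrow0,$$
*where the infimum is over all phases and all centres at mutual distance at least $L_\varepsilon$.*

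The assumptions on $u_0$ are the usual generic ones of inverse scattering [1, 3], and no smallness is required. If $\Sigma(u_0)$ is empty, the theorem says that no soliton ever appears. We do not treat noise of infinite variation, and we do not follow the centres and phases.

**Example 2.4.** Let $1+z=\rho e^{i\phi}$, with a smooth positive amplitude $\rho$ and a random phase $\phi$. Appendix A verifies Hypothesis 2 when $\phi$ has a density with respect to a certain Gaussian measure. The case $\rho=1$, $b=0$ is a mass-conserving noise, as in [5].

By [17], a potential with $\|u\|_1<\pi/2$ has no eigenvalue, and a positive potential with $\int u>(k-\frac12)\pi$ has at least $k$. Both conclusions persist under small perturbations in $L^1$. Hence deaths and births occur at a positive rate when $\nu_0$ charges sufficiently absorbing and amplifying profiles.

Section 3 collects estimates on $a$. Section 4 contains the time-averaged soliton resolution, and Section 5 the construction of the limit. Theorem 2.3 is proved in Section 6.

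## 3. Deterministic preliminaries

We use the following classical facts. See [12] for smooth decaying potentials and [18] for Sobolev spaces. Put
$$\mathsf r=|p_2|^2/|p|^2,\qquad \mathsf s=p_2\bar p_1/|p|^2 .$$

**(F1)** The function $a$ is holomorphic in $\zeta$ and tends to $1$ at infinity in each half-plane $\kappa\ge h>0$, and in $\kappa\ge0$ if $u\in L^1$. Moreover $T(x,y)\to a\,e_1e_1^\top$ as $x\to\infty$, $y\to-\infty$. If $(u,\bar u)$ is replaced by an independent pair $(u,\tilde u)$, the Volterra series shows that $a$ is entire on $L^2\times L^2$ and bounded by $\exp(\|u\|_2\|\tilde u\|_2/2\kappa)$. Complex multiples of potentials are understood in this sense.

**(F2)** The function $a$ is invariant under $S_t$, translations and phase rotations. Multiplying $u$ by $e^{-2i\xi_0x}$ translates $a$ by $\xi_0$. We have $a(\cdot;Q_{\zeta_0})=B_{\zeta_0}$. For real $A$ near $1$, the only eigenvalue of $AQ_\zeta$ is $\xi+i(2A-1)\kappa$ [23].

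**(F3)** For $u\in C_c^\infty$, put $d\mu=\frac2\pi n(s;u)\,ds$. Then
$$M=\mu(\mathbb R)+4\sum\kappa_j,\qquad E=\int4s^2d\mu+\sum\Big(16\xi_j^2\kappa_j-\frac{16}3\kappa_j^3\Big),$$
$$n(ih;u)=\frac12\int\frac{h\,d\mu(s)}{s^2+h^2}-\sum\log|B_{\zeta_j}(ih)| .$$
By approximation, $4\sum\kappa_j\le M$ for every $u\in L^2$.

**(F4)** At an eigenvalue, $p=c\,e^{2i\zeta x}(-q_2,q_1)^\top$ with $c\neq0$. Put $X=\log|c|/2\kappa$. Then $|p|/|q|=e^{-2\kappa(x-X)}$, and since $|p|,|q|\le1$,
$$|p(x)|\,|q(x)|\le e^{-2\kappa|x-X|}.\tag{3.1}$$
The point $X$ moves with the potential under translations. For a simple eigenvalue, $X(S_tu)=X(u)-4\xi t$.

**(F5)** Let $u\in H^1$ have a simple eigenvalue $\zeta_0$. Its Bäcklund transform $v=u+4\kappa_0\bar{\mathsf s}$, with $\mathsf s$ evaluated at $\zeta_0$, satisfies $a(\cdot;v)=a(\cdot;u)/B_{\zeta_0}$ and $M(v)=M(u)-4\kappa_0$. The map $u\mapsto v$ commutes with $S_t$ and with translations.

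We add some direct consequences of (2.1). First,
$$(\log|p|)'=-2\kappa\mathsf r,\qquad n=2\kappa\int\mathsf r,\qquad \mathsf s'=2i\zeta\mathsf s-\bar u(1-2\mathsf r)+4\kappa\mathsf r\mathsf s .\tag{3.2}$$
In particular, $\|v\|_{H^1}$ in (F5) is bounded in terms of $|\zeta_0|$ and $\|u\|_{H^1}$.

Since transfer matrices are contractions, Duhamel's formula gives
$$|a(\zeta;u+f)-a(\zeta;u)|\le\|f\|_1.\tag{3.3}$$
If $f$ is supported in $[y-1,y+1]$, the right side may be multiplied by $|q(y+1)|\,|p(y-1)|$.

Let $\mathcal R=(\partial_x-2i\zeta)^{-1}$. Its norm is at most $1/2\kappa$ on $L^2$ and on $L^\infty$, and at most $1/(2\sqrt\kappa)$ from $L^1$ to $L^2$. We have $a-1=\int up_2$, $2i\zeta p_2=p_2'+\bar up_1$ and $p_2'=-\mathcal R((\bar up_1)')$. Hence
$$|a(\zeta;u)-1|\le C(\|u\|_{H^1})\,(1+\kappa^{-1})\,|\zeta|^{-1}.\tag{3.4}$$

Finally, $|a|\le\|T(R,-R)\|$, and the right side tends to $|a|$ as $R\to\infty$. Therefore, for potentials in $L^2$,
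$$f_k\to f\ \text{locally uniformly}\quad\Longrightarrow\quad|a(\zeta;f)|\ge\limsup|a(\zeta;f_k)|.\tag{3.5}$$

**Lemma 3.1.** *Let $f_1,\dots,f_k$ range over a relatively compact subset of $L^1$, and let $h>0$. As $\min_{i\ne j}|x_i-x_j|\to\infty$,*
$$a\Big(\zeta;\sum f_i(\cdot-x_i)\Big)-\prod a(\zeta;f_i)\to0,$$
*uniformly in the $f_i$ and in $\kappa\ge h$.*

*Proof.* By (3.3) we may assume that the $f_i$ are supported in a fixed interval. Across a gap of length $d$, the transfer matrix differs from $e_1e_1^\top$ by $e^{-2\kappa d}$. ∎

The next lemma separates a radiation term, small only in $L^\infty$, from an integrable term.

**Lemma 3.2.** *Let $u=Q+w$, where $Q\in L^1\cap L^2$, $w\in L^2$ and $\|w\|_\infty\le\beta\kappa$ with $\beta\le\beta_1$. Put $m=-\mathcal R\bar w$, $\Gamma=\int wm$ and $\ell=-\operatorname{Re}\Gamma=2\kappa\|m\|_2^2$. Then*
$$\ell\le C(\beta_1,\|Q\|_1)\,(1+n(\zeta;u)).$$
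*Moreover, for complex $|A|\le2$,*
$$a(\zeta;Au)=e^{A^2\Gamma}\big(a(\zeta;AQ)+O(\beta)\big),\tag{3.6}$$
*with a constant depending only on upper bounds for $\beta_1$, $\|Q\|_1$ and $\ell$.*

*Proof.* By (3.2),
$$\mathsf s-m=\mathcal R\big[-\bar Q(1-2\mathsf r)+2\mathsf r\bar w+4\kappa\mathsf r\mathsf s\big].$$
Both $\|\mathsf r\|_2$ and $\|\mathsf s\|_2$ are at most $(n/2\kappa)^{1/2}$. This gives the bound on $\ell$.

For (3.6), write the left Jost solution of $Au$ as $\exp(A^2\int_{-\infty}^xwm)\,(y_1,\,Amy_1+y_2)$. Then $y(-\infty)=e_1$, $a(\zeta;Au)=e^{A^2\Gamma}y_1(\infty)$, and
$$y_1'=A^2Qm\,y_1+A(Q+w)y_2,\qquad y_2'=-(A\bar Q+A^3um^2)y_1+\big(2i\zeta-A^2(Q+2w)m\big)y_2 .$$
We have $|m|\le\beta/2$, $|Aw|\le2\beta_1\kappa$ and $2|A^2wm|\le\kappa/2+32\beta_1^2\kappa|m|^2$. Hence $Y=|y_1|+(1+4\beta_1)|y_2|$ satisfies
$$Y'+\kappa|y_2|\le C(\beta_1)\,(|Q|+\kappa|m|^2)\,Y .$$
By Gronwall's lemma, $\sup Y+\kappa\int|y_2|\le C$.

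The system for $y$ is the system (2.1) for $AQ$, with a forcing term bounded by
$$C\beta\big[(|Q|+\kappa|m|^2)Y+\kappa|y_2|\big].$$
This term has integral $O(\beta)$. The transfer matrices of $AQ$ have norm at most $e^{2\|Q\|_1}$, so Duhamel's formula gives (3.6). ∎

We now estimate the effect of one kick on $n$. When $a(\zeta;u)\ne0$, put
$$\varrho=\sup_y\frac{|q(y+1)|\,|p(y-1)|}{|a|}\in[1,e^{n}].$$

**Lemma 3.3.** (i) *Let $f\in L^2$ be supported in an interval of length $2$, and let $\varphi(\lambda)=n(\zeta;u+\lambda f)$. Then*
$$\varphi'(0)^2\le C(\varrho^2-1)\|f\|_1^2 .$$
*If $\varrho\|f\|_1\le3/4$, then $\varphi$ is finite on $[0,1]$ and $|\varphi(1)-\varphi(0)-\varphi'(0)|\le C\varrho^2\|f\|_1^2$.*

(ii) *Let $u=Q+w$ be as in Lemma 3.2. Suppose that $n(\zeta;u)\le N$, $\|Q\|_1\le C_0$ and $|a(\zeta;Q)|\ge1-C_0\kappa$, with $\kappa$ small in terms of $C_0$. Then*
$$\varrho^2-1\le C_1\kappa+C_*\beta,\qquad\big|\partial_An(\zeta;Au)|_{A=1}-2n(\zeta;u)\big|\le C_1+C_*\beta .$$
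*Here $C_1$ depends only on $C_0$, while $C_*$ depends on $C_0$, $N$ and $\beta_1$.*

*Proof.* (i) The entire function $g(\lambda)=a(\zeta;u+\lambda f)/a(\zeta;u)$ is bounded by $\varrho e^{|\lambda|\|f\|_1}$. For real $\lambda$ it satisfies $|g|\le\varrho$ and $|g-1|\le\varrho|\lambda|\|f\|_1$. On the interval $\varrho|\lambda|\|f\|_1\le3/4$ we thus have $|g|\ge1/4$, and Cauchy's estimates give $|\varphi''|\le C\varrho^2\|f\|_1^2$. This proves the second assertion.

Also $\varphi\ge\varphi(0)-\log\varrho$. If $\log\varrho\le1/2$, Taylor's formula at the two points with $\varrho|\lambda|\|f\|_1=\sqrt{\log\varrho}$ gives the first assertion. Otherwise it follows from $|\varphi'(0)|\le\varrho\|f\|_1$.

(ii) Let $p_Q,q_Q$ be the Jost solutions of $Q$. The Wronskian $W=p\wedge p_Q$ satisfies $|W'-2i\zeta W|\le|w|$, so $|W|\le\beta/2$. Since $|p|\ge e^{-N}$ and $|p_Q|\ge1/2$, the angle between the complex lines spanned by $p$ and $p_Q$ is $O(\beta e^N)$. The same holds for $q$ and $q_Q$.

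The angle between $p_Q$ and $q_Q^*$ has cosine at least $|a(\zeta;Q)|$, so it is $O(\sqrt{C_0\kappa})$. Now $|a|=|p||q|\cos\angle(p,q^*)$, and $|p(y-1)|\le e^{4\kappa}|p(y+1)|$ by (3.2). This gives the bound on $\varrho$ when $\beta e^N$ is small. Otherwise we use $\varrho\le e^N$.

Put $G(A)=e^{-A^2\Gamma}a(\zeta;Au)$. For real $A$ we have $n(\zeta;Au)=A^2\ell-\log|G(A)|$, so the last quantity to be estimated is at most $2|\log|G(1)||+|G'(1)/G(1)|$. If $\beta$ is small in terms of $C_0,N,\beta_1$, then (3.6) gives $|G(1)|\ge1/4$ and $|G|\le e^{2C_0}+1$ on $|A|\le2$. In any case $|G(1)|\ge e^{-N}$ and $|G|\le C_*$ there. Cauchy's estimate concludes the proof. ∎

## 4. A time-averaged soliton resolution

For an integer $K\ge2$, let $D_K=\{|\zeta|\le K,\ \kappa\ge1/K\}$. Let $\mathcal O_K$ be the compact set of configurations of at most $K$ points of $D_K$ whose real parts differ by at least $1/K$. An *$L$-train* is a sum of at most $K^3$ solitons with eigenvalues in $D_K$ and centres at mutual distance at least $L$. The empty sum is allowed.

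**Technical Lemma 4.1.** *Given $K$ and $N\ge1$, there is $h_*>0$ with the following property. Let $h\le h_*$ and $L,\delta>0$, and let $T_0$ be large enough in terms of these parameters. Suppose that*
$$\|u\|_{H^1}\le K,\qquad n(\cdot;u)\le N\ \text{ on the line }\kappa=h,\qquad\Sigma_h(u)\in\mathcal O_K .$$
*Then for all $t\in[0,T_0]$ outside a set of measure $\delta T_0$, the function $S_tu$ is within $200Nh$ of an $L$-train in $L^\infty$.*

It is essential that the error is linear in $h$. The proof needs two lemmas.

**Lemma 4.2.** *Let $v\in H^1$ satisfy $n(\cdot;v)\le N$ on the half-plane $\kappa\ge h$, and $ME<P^2$. Then $\|v\|_\infty\le15Nh$.*

*Proof.* After a Galilean boost we have $E<0$. Then
$$\|v\|_\infty^4\le M\|v_x\|_2^2<M\|v\|_4^4\le M^2\|v\|_\infty^2,$$
so $\|v\|_\infty\le M$. It suffices to prove $M\le15h\,n(ih;v)$.

Approximations of $v$ in $H^1$ eventually have $E<0$ and no eigenvalue in $\kappa\ge h$. We may therefore assume $v\in C_c^\infty$. The measure $\tilde\mu=\mu+4\sum\kappa_j\delta_{\xi_j}$ has total mass $M$. Since $\kappa_j<h$ and $E<0$, (F3) gives $\int s^2d\tilde\mu\le h^2M/3$. Hence $\tilde\mu([-h,h])\ge2M/3$. Since
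$$-\log|B_{\zeta_j}(ih)|\ge\frac{2h\kappa_j}{\xi_j^2+(h+\kappa_j)^2},$$
(F3) also gives $n(ih;v)\ge\tilde\mu([-h,h])/10h$. ∎

**Lemma 4.3.** *In (F5), suppose that $\|v\|_\infty\le\kappa_0/3$. Then $\|u-Q\|_\infty\le11\|v\|_\infty$ for some soliton $Q$ with eigenvalue $\zeta_0$.*

*Proof.* The ratio $\mathsf m=p_2/p_1$ satisfies
$$\mathsf m'=2i\bar\zeta_0\mathsf m-\bar v-v\mathsf m^2,\qquad u=v-4\kappa_0\frac{\bar{\mathsf m}}{1+|\mathsf m|^2}.$$
It tends to $0$ at $-\infty$ and, by (F4), to $\infty$ at $+\infty$. Choose $x_0$ with $|\mathsf m(x_0)|=1$, and put $\mathsf m_0=\mathsf m(x_0)e^{2i\bar\zeta_0(x-x_0)}$.

We integrate backwards from $x_0$. As long as $|\mathsf m|\le2$, we get $|\mathsf m-\mathsf m_0|\le5\|v\|_\infty/2\kappa_0<1$. Hence this bound holds for all $x\le x_0$. In the same way, $1/\mathsf m-1/\mathsf m_0$ satisfies it for $x\ge x_0$.

The function $\bar{\mathsf m}/(1+|\mathsf m|^2)$ is $1$-Lipschitz both in $\mathsf m$ and in $1/\mathsf m$. Finally, $-4\kappa_0\bar{\mathsf m}_0/(1+|\mathsf m_0|^2)$ is a soliton with eigenvalue $\zeta_0$. ∎

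*Proof of Technical Lemma 4.1.* Suppose that the conclusion fails for a sequence $u_k$ and times $T_k\to\infty$. We may assume that $\Sigma_h(u_k)\to\boldsymbol\zeta\in\mathcal O_K$.

*A stationary measure.* Let $\mathcal X$ be the weak $H^1$ closure of the functions $(S_tu_k)(\cdot+y)$, with $t,y\in\mathbb R$. It is a compact metrizable space, in which convergence is locally uniform convergence. Translations and $S_t$ act on it continuously. For $S_t$, this follows from local compactness and uniqueness of solutions in $L^\infty_tH^1$.

On $\mathcal X\setminus\{0\}$ consider the measures
$$\Xi_k=\frac1{T_k}\int_0^{T_k}\!\!\int_{\mathbb R}\delta_{(S_tu_k)(\cdot+y)}\,dy\,dt .$$
Since $\int|f(x)|^2d\Xi_k(f)\le K^2$ for every $x$, they are uniformly bounded on compact sets. A subsequence converges vaguely to a measure $\Xi$, which is invariant under translations and under $S_t$. The measure $\Pi=|f(0)|^2\,\Xi$ is finite. It has the same translation invariant null sets as $\Xi$.

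For bounded, Borel, translation invariant $G$, we claim that
$$\int G(S_tf)\,d\Pi=\int G\,d\Pi .\tag{4.1}$$
This is an instance of the mass transport principle. Insert $1=\int|f(y)|^2dy/M(f)$, translate by $-y$, and use conservation of mass. This gives $\int G\,|S_tf(0)|^2d\Xi=\int G\,|f(0)|^2d\Xi$. Now replace $G$ by $G\circ S_t$ and use the invariance of $\Xi$.

*At most one soliton.* By the minimum principle and (3.5), $\Xi$-almost every $f$ satisfies
$$|a(\cdot;f)|\ge e^{-N}\prod_{\zeta_j\in\boldsymbol\zeta}|B_{\zeta_j}|\ \text{ on }\kappa\ge h,\qquad |a(\cdot;f)|\ge e^{-N}\ \text{ on }\kappa=h .$$
Thus $\Sigma_h(f)$ consists of simple eigenvalues belonging to $\boldsymbol\zeta$. On the set where two of them are present, $\arctan(X_i-X_j)$ is translation invariant and, by (F4), strictly monotone along the flow. By (4.1), this set is null.

*The remainder is small.* Put $v=f$ if $\Sigma_h(f)$ is empty. Otherwise let $v$ be the Bäcklund transform of $f$. By the minimum principle, $n(\cdot;v)\le N$ on $\kappa\ge h$.

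Let $\chi\in C_c^\infty$ be odd with $\chi'(0)=1$. With $\rho=|v|^2$ and $j=\operatorname{Im}(\bar vv_x)$, put
$$I_R(v)=\iint R\,\chi\Big(\frac{x-y}R\Big)j(x)\rho(y)\,dx\,dy .$$
Along the flow, $\rho_t=-2j_x$ and $j_t=(\frac12\rho_{xx}-2|v_x|^2+|v|^4)_x$. Therefore
$$\frac{dI_R}{dt}=\iint\chi'\Big(\frac{x-y}R\Big)\big[(2|v_x|^2-|v|^4)(x)\rho(y)-2j(x)j(y)\big]dx\,dy+O(R^{-2}).$$
As $R\to\infty$, this converges boundedly to $2(ME-P^2)+M\|v\|_4^4$. The limit is positive on the invariant set $\mathcal Y=\{v\ne0,\ M(v)E(v)\ge P(v)^2\}$. Applying (4.1) to $1_{\mathcal Y}I_R(v)$ shows that $\mathcal Y$ is null.

By Lemmas 4.2 and 4.3, $\Xi$ is therefore carried by the closed set $\mathcal G$ of those $f$ with $\|f-Q\|_\infty\le165Nh$, where $Q$ is zero or a soliton with eigenvalue in $D_K$.

*Conclusion.* For $r>0$, the compact set $\{\operatorname{dist}(\cdot,\mathcal G)\ge r\}$ has $\Xi_k$-measure tending to zero. If one translate of a function is at distance at least $2r$ from $\mathcal G$, then an interval of translates, of fixed length, is at distance at least $r$. So for any $L'$, and all $t$ outside a set of measure $o(T_k)$, the function $g=S_tu_k$ has the following property. On every interval of length $L'$, it is within $170Nh$ of zero or of a soliton with eigenvalue in $D_K$.

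Take $h_*$ small and $L'$ large. The set $\{|g|\ge1/K\}$ then splits into groups of diameter at most $C(K)$, at mutual distance at least $L'/3$. Each group surrounds the centre of a soliton $Q_j$ that approximates $g$ on the interval of length $L'$ around the group. Each accounts for mass at least $1/K$, so there are at most $K^3$ groups.

At a point farther than $L'/4$ from all groups, the local soliton is centred more than $L'/8$ away, so $|g|\le171Nh$ there. Hence $\|g-\sum Q_j\|_\infty\le200Nh$, a contradiction. ∎

## 5. Existence and uniqueness of the limit process

**Proposition 5.1.** *Assume Hypotheses 1 and 2. For $F\in C_c^1(\mathcal O)$, the function $\mathcal AF$ is bounded and continuous on $\mathcal O$. The martingale problem for $\mathcal A$, stopped on leaving a compact subset of $\mathcal O$, is well posed. Its solution is global, and almost surely stays in a compact subset of $\mathcal O$ on each bounded time interval.*

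*Proof.* We have $|Q_\zeta(x)|\le1/|x|$ and $\|Q_\zeta\|_1=\pi$. Hence there is a set of *big* kicks, of finite $\nu$-measure, outside which $\|zQ_\zeta\|_1\le1/2$ for all $\zeta$.

For the other kicks, (3.3) and Rouché's theorem show that $(1+z)Q_\zeta$ has exactly one eigenvalue $\zeta'$, with $|B_\zeta(\zeta')|\le\|zQ_\zeta\|_1$. Moreover
$$\int\|zQ_\zeta\|_1\,\nu(dz)=\pi\int\|z\|_1\,\nu_0(dz).$$
The assertions on $\mathcal AF$ follow, using Hypothesis 2(i) and dominated convergence.

By (F2), the displacement $\zeta'-\zeta$ depends only on $\kappa$ and $z$. The eigenvalue is a smooth function of the potential in $L^1$. So the $\kappa$-derivative of the displacement is locally bounded by $C(\|zQ_{i\kappa}\|_1+\|z\,\partial_\kappa Q_{i\kappa}\|_1)$, which is $\nu$-integrable.

Between big kicks, a particle therefore solves a stochastic equation with locally Lipschitz coefficients. Both $\log\kappa$ and $\xi$ have finite variation, and $\xi$ moves only by jumps. A big kick produces finitely many offspring, by Hypothesis 2(i). Interlacing constructs the process, and pathwise uniqueness gives uniqueness for the martingale problem [20].

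Let $\mathfrak m=4\sum\kappa_j$. By (F3), the offspring of a kick contribute at most $\|(1+z)Q_\zeta\|_2^2$ to $\mathfrak m$. So $e^{-Ct}\mathfrak m_t$ is a local supermartingale. Since $\|zQ_\zeta\|_1\le C\kappa$, only particles with $\kappa\ge c$ can branch, and there are at most $\mathfrak m/4c$ of them. Hence there is no explosion.

It remains to show that real parts never coincide. Call a pair $(\zeta,\zeta')$ *safe* if, almost surely, no descendant of $\zeta$ ever has the same real part as a descendant of $\zeta'$, left limits included.

The closure of the range of a pure jump function of finite variation is Lebesgue null. Indeed, after removing finitely many jumps, the remaining variation is arbitrarily small. So the differences of real parts between the two families form a null set. Shifting $\xi$ shifts the whole family of $\zeta$. By Fubini's theorem, for given $\zeta'$ and $\kappa$, the pair is safe for almost every $\xi$.

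By Hypothesis 2(ii), siblings almost surely form safe pairs. Consider now two initial particles, and a set of kicks of finite but very large $\nu$-measure. With probability close to one, the first particle receives such a kick before any other big kick and before the real parts have met. By Hypothesis 2(ii), the resulting pairs are safe. ∎

## 6. Convergence to the branching process – Proof of Theorem 2.3

The proof has five steps. We first introduce a slowly rising height $h_t$ and a stopping time. We then show that, before this time, the solution is usually within $O(h_t)$ of a train. The third and main step shows that no eigenvalue can cross the height $h_t$. The last two steps identify the limit. We write $u_t=u^\varepsilon(t)$.

**Step I. Parameters and stopping times.** They are chosen in the order
$$K,\quad\delta,\quad N,\quad\gamma,\quad J,\quad\Lambda,\quad L,$$
and then $\varepsilon\to0$. Constants $C$ depend only on $u_0,\nu,b,T,K,\delta$. Constants $C_*$ may also depend on $N$.

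Take $K$ so large that $\Sigma(u_0)$ is interior to $\mathcal O_K$, and let $\delta<1/2$. Call a kick *dangerous* for a soliton $Q$ if $\inf_{\mathbb R}|a(\cdot;(1+z)Q)|<\delta$. Put
$$r(\delta)=K^3\sup_{\zeta\in D_K}\nu\{z\text{ is dangerous for }Q_\zeta\}.$$
By Hypothesis 2(i), (3.3) and compactness of $D_K$, we have $r(\delta)\to0$ as $\delta\to0$.

The functions $(1+z)Q_\zeta$ with $\zeta\in D_K$ form a relatively compact subset of $L^1$. Hence there is $\kappa_*\in(0,1/2K)$ such that, in the strip $0\le\kappa\le\kappa_*$, the function $n(\cdot;u_0)$ is bounded and
$$|a(\cdot;(1+z)Q)|\ge\delta/2\quad\text{whenever $z$ is not dangerous for }Q.\tag{6.1}$$

Define a clock and a height by
$$V_t=t+\sum_{s\le t}\|z_su_{s-}\|_1^2,\qquad J_t=\lfloor\Lambda e^{-\gamma V_t}\rfloor,\qquad h_t=e^{-J_t},$$
where the sum runs over the kicks. The compensator of $V$ is at most $C(1+M(u_t))\,dt$. So $V_T$ is bounded in probability, uniformly in $\varepsilon$.

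The integer $J$ satisfies $e^{-J}\le\min(\kappa_*,h_*)$, and $\Lambda\ge(J+1)e^{\gamma K}$. We take $L\ge\Lambda$ so large that Lemma 3.1 holds with error $e^{-\Lambda}$ on $\kappa\ge e^{-\Lambda}$, for all $L$-trains and all kicked $L$-trains. Write $\hat{\boldsymbol\zeta}(u)=\Sigma_{e^{-J}}(u)$.

Call a time $s$ *good* if $\|u_{s-}-\mathbf Q_s\|_\infty<250Nh_{s-}$ for some $L$-train $\mathbf Q_s$. Such a train can be chosen predictably. Call $s$ *bad* otherwise. Consider the property

$(P_t)$: $n(\cdot;u_t)\le N$ on each line $\kappa=e^{-j}$ with $J\le j\le J_t$, and $u_t$ has no eigenvalue with $h_t\le\kappa\le e^{-J}$.

Let $\theta=\min(\theta_1,\theta_2,\theta_3,\theta_4)$, where:

* $\theta_1$ is the first time at which $\|u_t\|_{H^1}>K$ or $V_t>K$;
* $\theta_2$ is the first time at which $\hat{\boldsymbol\zeta}(u_t)\notin\mathcal O_K$;
* $\theta_3$ is the first good time with a kick that is dangerous for a soliton of $\mathbf Q_s$;
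* $\theta_4$ is the first time at which $(P_t)$ fails.

Clearly $\mathbb P(\theta_3\le T)\le Tr(\delta)$.

**Step II. Bad times are rare.**

**Claim 6.1.** *With the other parameters fixed, $\mathbb E\int_0^{\theta\wedge T}1_{\rm bad}\,dV\to0$ as $\varepsilon\to0$.*

*Proof.* Cut $[0,T]$ into intervals of length $\varepsilon T_0$. If an interval starts at $t_0<\theta$, then $u_{t_0}$ satisfies the assumptions of Technical Lemma 4.1 with $h=h_{t_0}$. This height takes finitely many values.

On that interval and before $\theta$, both $u_t$ and $S_{(t-t_0)/\varepsilon}u_{t_0}$ are bounded in $H^1$. Doob's inequality and Gronwall's lemma give
$$\mathbb E\sup_t\|u_t-S_{(t-t_0)/\varepsilon}u_{t_0}\|_2^2\le C(T_0)\,\varepsilon .$$
By interpolation, their distance in $L^\infty$ is less than $50Ne^{-\Lambda}$ with probability tending to one, uniformly over the intervals.

Since $h_t$ is nondecreasing and $T_0$ is arbitrarily large, the expected measure of the bad times tends to zero. The compensator of $V$ is at most $C\,dt$ before $\theta$, and the claim follows. ∎

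**Step III. No soliton emerges from the radiation.**

**Claim 6.2.** *There are $N$ and $\gamma$ such that, for all large $J$ and all $\Lambda,L$ as above,*
$$\limsup_{\varepsilon\to0}\mathbb P\big(\theta=\theta_4\le T,\ \theta<\theta_1\wedge\theta_3\big)\le C_*e^{-3J}.$$

*Proof.* Fix an integer $j\in[J,\Lambda]$ and a point $\zeta$ with $\kappa=e^{-j}$. Put $n_t=n(\zeta;u_t)$. Throughout, $t$ denotes a time with $t\le\theta\wedge T$, $t<\theta_1\wedge\theta_3$ and $J_t\ge j$.

At a good time $s\le t$, Lemma 3.1 gives $|a(\zeta;\mathbf Q_s)|\ge1-C\kappa$. So Lemma 3.3(ii) applies to $u_{s-}$, with $\beta=250Ne^jh_{s-}\le250N$. Define
$$\omega_s=\begin{cases}C_*(e^jh_{s-}+e^{-j})&\text{if $s$ is good,}\\ C_\Lambda&\text{if $s$ is bad,}\end{cases}$$
where $C_\Lambda\ge1$ is large and independent of $\varepsilon$. Then at all times
$$\varrho^2-1\le\omega_s,\qquad\big|\partial_An(\zeta;Au_{s-})|_{A=1}-2n_{s-}\big|\le C+\omega_s .\tag{6.2}$$
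At bad times this follows from $\varrho\le e^N$ and (F1).

*The integral of $\omega$.* The condition $J_t\ge j$ means that $V_t\le V^j:=\gamma^{-1}\log(\Lambda/j)$. Since $\Lambda e^{-\gamma v}-j\ge\gamma j(V^j-v)$, we have
$$e^jh_{s-}\le\exp\big(1-\gamma j(V^j-V_{s-})\big).$$
The right side increases with $V_{s-}$. Its integral against $dV_s$ on $[0,t]$ is therefore at most $e/(\gamma j)$, whatever the jumps of $V$.

Let $c>0$ be small, in terms of the constants $C$ only. Choose $\gamma$ large and then $J$ large. By Claim 6.1, on an event of probability tending to one,
$$\int_0^t\omega_s\,dV_s\le\frac cj\qquad\text{for all $j$ and $t$ as above.}\tag{6.3}$$
We work on this event. In particular, every kick satisfies $\omega_s\|z_su_{s-}\|_1^2\le c/j$.

*The jumps of $n$.* Let $\varphi_{s,z}(\lambda)=n(\zeta;(1+\lambda z)u_{s-})$. We show that each kick satisfies
$$n_s-n_{s-}-\varphi'_{s,z}(0)\le C(1+\omega_s)\|zu_{s-}\|_1^2 .\tag{6.4}$$

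Suppose first that $\|zu_{s-}\|_1\le1/2$. By (6.2), $\varrho^2\|zu_{s-}\|_1^2\le1/4+c$, so (6.4) follows from Lemma 3.3(i). This holds at every point of the line $\kappa=e^{-j}$, and no zero of $a$ meets the line along the segment from $u_{s-}$ to $u_s$. So the number of eigenvalues above the line does not change.

Suppose now that $\|zu_{s-}\|_1>1/2$. Then $\omega_s\le4c/j$, so $s$ is good. Write $u_{s-}=\mathbf Q_s+w$ and $\mathbf Q_s=\sum Q_i$. Apply Lemma 3.2 to
$$u_s=\big[(1+z)\mathbf Q_s+zw\big]+w .$$
The function $w$ is the same as before the kick, and hence so are $\Gamma$ and $\ell$. Using (3.3) and Lemma 3.1, and enlarging $C_*$ in the definition of $\omega$, we obtain on the whole line
$$\Big|e^{-\Gamma}a(\zeta;u_s)-\prod_ia(\zeta;(1+z)Q_i)\Big|\le\omega_s,\qquad|e^{-\Gamma}a(\zeta;u_{s-})|\le2 .$$
By (6.1), the product has modulus at least $(\delta/2)^{K^3}$. For $c$ small, it follows that $n_s-n_{s-}\le C$. Since $|\varphi'_{s,z}(0)|\le C$ by Lemma 3.3(i), this proves (6.4).

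By Rouché's theorem, the number of eigenvalues of $u_s$ above the line is the total number of eigenvalues of the functions $(1+z)Q_i$. This number does not depend on $j$.

*Itô's formula.* The process $u$ is an $L^2$-valued semimartingale. By (F2), neither the Hamiltonian term nor $\operatorname{Im}c_\nu$ contributes to $dn$. Put $b'=b+\operatorname{Re}c_\nu$ and
$$\mathcal N_t=\int_0^t\!\!\int_Z1_{\{s\le\theta,\ J_{s-}\ge j\}}\,e^{-2b's}\varphi'_{s,z}(0)\,\tilde\eta(dz,ds).$$
Itô's formula, (6.2) and (6.4) give
$$e^{-2b't}n_t\le n_0+\mathcal N_t+C\int_0^t(1+\omega_s)\,dV_s .\tag{6.5}$$
By Lemma 3.3(i) and (6.3), for $c$ small,
$$[\mathcal N]_t+\langle\mathcal N\rangle_t\le C\int_0^t\omega_s\,dV_s\le\frac1{10j}.$$
By Lemma B.1, outside an event of probability $e^{-5j}$, we have $\mathcal N_t\le1$ for all such $t$. Then (6.5) gives $n_t\le N_1$, where $N_1\ge0$ *does not depend on* $N,\gamma,J,\Lambda$. We choose $N=N_1+2$.

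*All points of all lines.* By (3.4), $|a|\ge1/2$ on the line $\kappa=e^{-j}$ when $|\xi|\ge Ce^j$. On the rest of the line take a net of spacing $e^{-N-j}$. It has at most $C_*e^{2j}$ points. Since $|a|\le1$ on $\mathbb C_+$, we have $|\partial_\zeta a|\le1/2\kappa$. So $n\le N-2$ on the net implies $n\le N-1$ on the line.

The exceptional events have total probability at most $C_*\sum_{j\ge J}e^{-3j}$. Outside them, if $\theta\le T$ and $\theta<\theta_1\wedge\theta_3$, then $n(\cdot;u_\theta)\le N-1$ on all the lines with $J\le j\le J_\theta$. These lines have the same number of eigenvalues above them just before $\theta$. By the discussion of the jumps, the same is true at time $\theta$.

Thus $(P_\theta)$ holds with a strict margin. By right continuity it holds shortly after $\theta$, so $\theta_4>\theta$. ∎

**Step IV. Convergence of the generator.** Call $u$ *admissible* if $\|u\|_{H^1}\le K$, $\hat{\boldsymbol\zeta}(u)\in\mathcal O_K$, and $n(\cdot;u)\le N$ on the line $\kappa=e^{-J}$. The state $u_{s-}$ is admissible for $s\le\theta$.

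For admissible $u$, the minimum principle gives $|a|\ge e^{-N}\prod|B_{\zeta_j}|$ above this line. By (F1), the points $\zeta_j$ depend smoothly on the potential near $u$.

Let $f$ be supported in $[y-1,y+1]$, with $\|f\|_1\le1/C_*$. By Rouché's theorem, $\hat{\boldsymbol\zeta}(u+f)$ consists of one simple eigenvalue $\zeta_j'$ near each $\zeta_j$. The local form of (3.3), together with (3.1), gives
$$|\zeta_j'-\zeta_j|\le C_*|a(\zeta_j;u+f)|\le C_*e^{-2|y-X_j|/K}\|f\|_1 .\tag{6.6}$$
The kicks with $\|zu\|_1>1/C_*$ have $\nu$-measure at most $C_*$.

For $F\in C_c^1(\mathcal O)$, put $\Phi(u)=F(\hat{\boldsymbol\zeta}(u))$ and
$$\mathcal L\Phi(u)=b\,\partial_A\Phi(Au)|_{A=1}+\int_Z\big[\Phi((1+z)u)-\Phi(u)\big]\nu(dz).$$
By (6.6), the integral converges absolutely, and $\mathcal L\Phi$ is bounded on admissible states. Itô's formula shows that
$$\Phi(u_{t\wedge\theta})-\int_0^{t\wedge\theta}\mathcal L\Phi(u_s)\,ds$$
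is a martingale.

**Claim 6.3.** *Let $u_k$ be admissible, and let $\mathbf Q_k$ be $L_k$-trains with $L_k\to\infty$ and $\|u_k-\mathbf Q_k\|_\infty\to0$. Then the eigenvalues of the solitons of $\mathbf Q_k$ and the points of $\hat{\boldsymbol\zeta}(u_k)$ are asymptotically the same, and*
$$\limsup_k\big|\mathcal L\Phi(u_k)-\mathcal AF(\hat{\boldsymbol\zeta}(u_k))\big|\le2\|F\|_\infty\,r(\delta).$$

*Proof.* Along a subsequence, $\mathbf Q_k$ has a fixed number of solitons, with centres $x_i^k$ and eigenvalues converging to points $\zeta_i$. Lemmas 3.1 and 3.2 give, uniformly on $\kappa\ge e^{-J}$,
$$e^{-A^2\Gamma_k}a(\cdot;Au_k)\to\prod_ia(\cdot;AQ_{\zeta_i}),$$
$$e^{-\Gamma_k}a\big(\cdot;(1+z(\cdot-x_i^k))u_k\big)\to a(\cdot;(1+z)Q_{\zeta_i})\prod_{l\ne i}B_{\zeta_l}.$$
Here $\Gamma_k$ is holomorphic, and $\ell\le\|u_k-\mathbf Q_k\|_2^2/2\kappa$ is bounded.

By Rouché's theorem, the first limit gives $\hat{\boldsymbol\zeta}(u_k)\to\{\zeta_i\}$. By (F2) and Cauchy's formula, it also shows that the $A$-derivatives of these eigenvalues at $A=1$ tend to $2i\kappa_i$.

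If $z$ is not dangerous for $Q_{\zeta_i}$, the second limit and (6.1) show that the configuration after the kick converges to the one in Definition 2.2. Dominated convergence handles the kicks within distance $R$ of a centre. The dangerous ones cause an error of at most $2\|F\|_\infty r(\delta)$.

At distance more than $R-1$ from the centres, $|u_k|\le Ce^{-R/K}+o(1)$. By (6.6), the remaining kicks contribute at most $C_*(e^{-R/K}+o(1))$ times $\|F\|_{C^1}$. Let $R\to\infty$ and use the continuity of $\mathcal AF$. ∎

**Step V. Conclusion.** Keep $K$ fixed. At good times before $\theta$, the distance to the train is at most $250N\exp(1-\Lambda e^{-\gamma K})$. This tends to zero as $\Lambda\to\infty$.

By Claims 6.1–6.3 and a diagonal argument, we can let $\delta\to0$ and $J,\Lambda,L\to\infty$ with $\varepsilon$, in the order of Step I, so that the following hold:

* $\mathbb P(\theta=\theta_3\wedge\theta_4\le T,\ \theta<\theta_1)\to0$;
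* the infimum in assertion 3, formed with $\hat{\boldsymbol\zeta}(u_t)$ and $L$, tends to zero in measure on $\{t<\theta\wedge T\}$;
* for every $F$ in a countable dense subalgebra of $C_c^1(\mathcal O)$,
$$\mathbb E\int_0^{\theta\wedge T}\big|\mathcal L\Phi(u_s)-\mathcal AF(\hat{\boldsymbol\zeta}(u_s))\big|\,ds\to0 .$$

Let $\boldsymbol\zeta^\varepsilon_t=\hat{\boldsymbol\zeta}(u_t)$ up to time $\theta$. After $\theta$, continue it as a soliton branching process driven by independent noise. If $\hat{\boldsymbol\zeta}(u_\theta)\notin\mathcal O$, send it to $\partial$ instead. Then
$$F(\boldsymbol\zeta^\varepsilon_t)-\int_0^t\mathcal AF(\boldsymbol\zeta^\varepsilon_s)\,ds$$
is a martingale, up to an error whose supremum on $[0,T]$ tends to zero in $L^1$.

Since $\mathcal AF$ is bounded, the family $\boldsymbol\zeta^\varepsilon$ is tight [11, §3.9]. Every limit point solves the martingale problem until it leaves a compact subset of $\mathcal O$ [11, §§4.6, 4.8]. By Proposition 5.1, $\boldsymbol\zeta^\varepsilon$ converges in law to the soliton branching process $\boldsymbol\zeta$.

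If $\theta=\theta_2<\theta_4$, then $\boldsymbol\zeta^\varepsilon_\theta$ is not interior to $\mathcal O_K$. Therefore
$$\limsup_{\varepsilon\to0}\mathbb P(\theta\le T)\le\sup_\varepsilon\mathbb P(\theta_1\le T)+\mathbb P\big(\boldsymbol\zeta_t\text{ or }\boldsymbol\zeta_{t-}\notin\operatorname{int}\mathcal O_K\text{ for some }t\le T\big).$$
The right side tends to zero as $K\to\infty$, by Lemma 2.1 and Proposition 5.1. A final diagonal argument in $K$ gives all three assertions, with $h_\varepsilon=e^{-J}$ and $L_\varepsilon=L$. ∎

## Appendix A. Generic kicks

Let $\chi$ be smooth, positive on $(-1,1)$ and zero elsewhere. Let $\mathfrak g$ be the law of $\chi(x)\int_{-1}^x\int_{-1}^s\mathsf B(r)\,dr\,ds$, where $\mathsf B$ is a real Brownian motion started at time $-1$. Let $\mathfrak p$ be any $\sigma$-finite measure on smooth positive functions equal to $1$ outside $[-1,1]$.

**Proposition A.1.** *Suppose that $\nu_0$ is the image under $(\rho,\phi)\mapsto\rho e^{i\phi}-1$ of a measure that is absolutely continuous with respect to $\mathfrak p\otimes\mathfrak g$. Then Hypothesis 2 holds.*

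The density is arbitrary, so it can be chosen to satisfy Hypothesis 1. Infinite total mass is possible, for instance with $\rho=1$.

*Proof.* Fix $Q$, $\rho$ and the position of the kick, which we may take to be $0$. Let $I=(-1,1)$ and $u=\rho e^{i\phi}Q$. Then $|u|$ is smooth and positive. For $\mathfrak g$-almost every $\phi$, the function $u$ is smooth on no subinterval of $I$.

Let $\zeta_1,\dots,\zeta_k$ be distinct zeros of $a(\cdot;u)$ in the closed half-plane. We claim that the differential of $\phi\mapsto(a(\zeta_j;u))_j\in\mathbb C^k$ is onto along $C_c^\infty(I;\mathbb R)$.

Put $\psi_j=e^{-i\zeta_jx}p(x;\zeta_j)$ and $\tilde\psi_j=(\bar\psi_{j,2},-\bar\psi_{j,1})^\top$. Since $qp=0$, the derivative of $a(\zeta_j;u)$ in a direction $f$ is a nonzero multiple of $\int(f\psi_{j,2}^2+\bar f\psi_{j,1}^2)$. For complex numbers $c_j$, define
$$\begin{pmatrix}F_l&H_l\\H_l&G_l\end{pmatrix}=\sum_j\big(c_j\zeta_j^l\,\psi_j\psi_j^\top+\bar c_j\bar\zeta_j^{\,l}\,\tilde\psi_j\tilde\psi_j^\top\big).$$
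Then $G_l=\bar F_l$, and (2.1) gives
$$F_l'=-2iF_{l+1}+2uH_l,\qquad H_l'=uG_l-\bar uF_l .$$

If the differential is not onto, there is $(c_j)\neq0$ with $\operatorname{Im}(\bar uF_0)=0$ on $I$. On a subinterval where $F_0\neq0$, we would have $u=\pm|u|F_0/|F_0|$. The $\psi_j$ would then solve a smooth closed system of differential equations, and $u$ would be smooth. So $F_0=0$ on $I$.

Suppose that $F_l=0$ on $I$. Then $H_l$ is constant and $F_{l+1}=-iuH_l$. If $H_l\ne0$, the same argument makes $u$ smooth. So $H_l=0$ and $F_{l+1}=0$.

By induction all these matrices vanish. Vandermonde's determinant gives $c_j=0$ for non-real $\zeta_j$. For real $\zeta_j$ it gives $c_j\psi_j\psi_j^\top+\bar c_j\tilde\psi_j\tilde\psi_j^\top=0$. Since $\psi_j$ and $\tilde\psi_j$ are linearly independent, again $c_j=0$. This proves the claim.

Choose increasing $d$-dimensional subspaces $E_d\subset C_c^\infty(I;\mathbb R)$ whose union is dense in $L^1(I)$. They lie in the Cameron–Martin space of $\mathfrak g$. So the conditional laws on the slices $\phi+E_d$ are absolutely continuous. The potential decays exponentially, so $a$ is smooth in $(\zeta,\phi)$ up to the real axis.

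Each of the differentials above is onto along $E_d$ for $d$ large enough. It therefore suffices to consider, in a fixed slice, the points where this holds.

* The pairs $(\phi,s)$ with $s$ real and $a(s)=0$ form a manifold of dimension $d-1$. Its projection to the slice is null. This proves (i).
* The pairs $(\phi,\zeta)$ with $a(\zeta)=0$ form a manifold of dimension $d$. Multiple zeros are the critical points of its projection to the slice. By Sard's theorem, they occur only for a null set of $\phi$.
* Where the zeros are simple, $\phi\mapsto(\zeta_1,\dots,\zeta_k)$ is a submersion. Preimages of null sets are then null. This proves (ii). ∎

## Appendix B. An exponential inequality

The following is a continuous-time form of an inequality in [2].

**Lemma B.1.** *Let $\mathcal N$ be a locally square integrable integral against $\tilde\eta$. Then*
$$\mathbb P\big(\mathcal N_t\ge1\text{ and }[\mathcal N]_t+\langle\mathcal N\rangle_t\le v\text{ for some }t\big)\le e^{-1/(2v)} .$$

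*Proof.* We have $e^{x-x^2/2}\le1+x+x^2/2$ for all real $x$. By Itô's formula, $\exp\big(\lambda\mathcal N-\frac{\lambda^2}2([\mathcal N]+\langle\mathcal N\rangle)\big)$ is therefore a positive supermartingale. Apply the maximal inequality with $\lambda=1/v$. ∎

## References

1. R. Beals, R. Coifman, Scattering and inverse scattering for first order systems, *Comm. Pure Appl. Math.* 37 (1984).
2. B. Bercu, A. Touati, Exponential inequalities for self-normalized martingales with applications, *Ann. Appl. Probab.* 18 (2008).
3. M. Borghese, R. Jenkins, K. McLaughlin, Long time asymptotic behavior of the focusing nonlinear Schrödinger equation, *Ann. Inst. H. Poincaré C* 35 (2018).
4. A. de Bouard, A. Debussche, Soliton dynamics for the Korteweg–de Vries equation with multiplicative homogeneous noise, *Electron. J. Probab.* 14 (2009).
5. A. de Bouard, E. Hausenblas, The nonlinear Schrödinger equation driven by jump processes, *J. Math. Anal. Appl.* 475 (2019).
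6. A. de Bouard, E. Hausenblas, M. Ondreját, Uniqueness of the nonlinear Schrödinger equation driven by jump processes, *NoDEA* 26 (2019).
7. Z. Brzeźniak, W. Liu, J. Zhu, The stochastic Strichartz estimates and stochastic nonlinear Schrödinger equations driven by Lévy noise, *J. Funct. Anal.* 281 (2021).
8. S. Chatterjee, Invariant measures and the soliton resolution conjecture, *Comm. Pure Appl. Math.* 67 (2014).
9. A. Debussche, E. Gautier, Small noise asymptotic of the timing jitter in soliton transmission, *Ann. Appl. Probab.* 18 (2008).
10. B. Dodson, J. Murphy, A new proof of scattering below the ground state for the non-radial focusing NLS, *Math. Res. Lett.* 25 (2018).
11. S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.
12. L. Faddeev, L. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987.
13. J. Garnier, Asymptotic transmission of solitons through random media, *SIAM J. Appl. Math.* 58 (1998).
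14. S. Gredeskul, S. Derevyanko, A. Kovalev, J. Prilepsky, Soliton propagation through a disordered system: statistics of the transmission delay, arXiv:0912.3392.
15. J. Holmer, K. Z. Zhang, A closed speed–position SDE for KdV solitons under multiplicative noise, arXiv:2611.37818.
16. Yu. Kivshar, B. Malomed, Dynamics of solitons in nearly integrable systems, *Rev. Mod. Phys.* 61 (1989).
17. M. Klaus, J. K. Shaw, On the eigenvalues of Zakharov–Shabat systems, *SIAM J. Math. Anal.* 34 (2003).
18. H. Koch, D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, *Publ. Math. IHÉS* 139 (2024).
19. S. Kuksin, A. Piatnitski, Khasminskii–Whitham averaging for randomly perturbed KdV equation, *J. Math. Pures Appl.* 89 (2008).
20. T. Kurtz, Equivalence of stochastic equations and martingale problems, in *Stochastic Analysis 2010*, Springer, 2011.
21. B. Liu, F. Xu, B. Yang, L. Zhang, Global well-posedness and scattering for energy-critical Schrödinger equations with conservative Marcus noise, arXiv:2609.37534.
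22. S. Peszat, J. Zabczyk, *Stochastic Partial Differential Equations with Lévy Noise*, Cambridge University Press, 2007.
23. J. Satsuma, N. Yajima, Initial value problems of one-dimensional self-modulation of nonlinear waves in dispersive media, *Prog. Theor. Phys. Suppl.* 55 (1974).
24. J. Villarroel, M. Montero, On the effect of random inhomogeneities in Kerr media modelled by a nonlinear Schrödinger equation, arXiv:1003.4408.
25. R. Westdorp, H. J. Hupkes, Stability of stochastically forced solitons in the Korteweg–de Vries equation, arXiv:2504.17407.
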